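\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[equation]{Remarks}

\renewcommand\theenumi{\roman{enumi}}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Sph{\mathbb{S}}
\newcommand\kk{\mathbf{k}}
\newcommand\F{\mathcal{F}}
\newcommand\Hyp{\mathcal{H}}
\newcommand\lie{\mathfrak}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\inner[1]{\langle#1\rangle}
\DeclareMathOperator\Per{Per}
\DeclareMathOperator\id{id}

\begin{document}

\title[Toric integrable geodesic flows]{The classification of toric
  integrable geodesic flows}
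\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D20; 53D25; 37J35}

\keywords{Integrable geodesic flows; moment maps; convexity; Maslov
  index.}


\begin{abstract}
Let $Q$ be a closed connected Riemannian manifold whose geodesic flow
is toric integrable, or is Liouville integrable with only elliptic
singularities.  We prove that $Q$ is a flat torus or is diffeomorphic
to the two-sphere, the projective plane, or a three-dimensional lens
space.  This completes a classification begun by Toth-Zelditch,
Lerman-Shirokova, and Lee-Tolman.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The geodesic flow of a closed Riemannian $n$-manifold $Q$ is
\emph{toric integrable} if an $n$-torus acts effectively on the
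punctured cotangent bundle of $Q$, preserving the tautological
$1$-form and the length of covectors.  Actions of this kind appear in
Colin de Verdi\`ere's work~\cite{CV80} of 1980 on joint spectra.
Toth and Zelditch~\cite{TZ02} met them in their study of bounded
eigenfunctions, and conjectured that toric integrable metrics on tori
are flat.  This was proved by Lerman and Shirokova~\cite{LS02}.

There remained the question of which manifolds carry a toric
integrable metric at all.  Using Lerman's classification of toric
contact manifolds~\cite{Le03}, Lee~\cite{Lee} found obstructions in
dimension three.  In 2011 Lee and Tolman~\cite{LT11} showed that $Q$
is homeomorphic to a torus if $\pi_1(Q)$ is infinite or if $n\ne3$ is
odd.  As far as we know, the case where $n\ge4$ is even and $\pi_1(Q)$
is finite has been open since.  Betti numbers cannot decide it: those
of the cosphere bundle of $\C\mathbb{P}^m$ agree with those of a toric
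contact manifold, namely a circle bundle over
$\C\mathbb{P}^{m-1}\times\C\mathbb{P}^m$.

In this paper we answer the question in all dimensions.  The answer
stays the same if the torus action is only assumed to exist near each
invariant torus, which is what happens for integrable systems with
elliptic singularities.

\begin{theorem}\label{theorem;main}
Let $Q$ be a closed connected Riemannian manifold of dimension
$n\ge2$.  Assume either that its geodesic flow is toric integrable, or
that it is Liouville integrable and every singular point on the unit
cosphere bundle is non-degenerate and elliptic.  Then the flow is
toric integrable, and one of the following holds.
\begin{enumerate}
\item
$Q$ is a flat torus.
\item
$n=2$ and $Q$ is diffeomorphic to $\Sph^2$ or $\R\mathbb{P}^2$.
\item
$n=3$ and $Q$ is diffeomorphic to a lens space (possibly $\Sph^3$).
\end{enumerate}
Conversely, the constant curvature metrics on these manifolds are
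toric integrable.
\end{theorem}

Thus in dimension $\ge4$ every Liouville integrable geodesic flow,
other than that of a flat torus, has a singular point which is
degenerate or has a hyperbolic or focus-focus component.

The proof has two ingredients.  The first, needed only for $n=3$, is a
known convexity property, which we reprove in the manner of
Chen-Sjamaar-Yang~\cite{CSY21}, who deal with symplectic moment maps
that exist only locally or on a covering manifold.  They divide such a
map by one of its components, observe that this projective rescaling
keeps the local moment cones convex, and apply a local-global
principle.  Our moment maps likewise live on a covering manifold
(Section~\ref{section;local}).  In Section~\ref{section;convex} we
rescale by the component attached to a facet and obtain a convex cone.
The covering group must fix a point of this cone, and that forces the
local torus actions to fit together.

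The second ingredient, which has no counterpart in~\cite{CSY21}, is a
gap theorem proved with microlocal sheaves in
Section~\ref{section;maslov}: a loop of contactomorphisms of a simply
connected cosphere bundle has Maslov index $0$ or at least $n-1$ in
absolute value.  The loop attached to a facet has index $2$, so
$n\le3$.  The two ingredients are combined in
Section~\ref{section;classification}, which also contains a version
without a metric, Theorem~\ref{theorem;singular}.  In
Section~\ref{section;examples} we give examples and prove a sharp
bound for actions of smaller tori, Theorem~\ref{theorem;rank}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{section;preliminary}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section fixes notation and introduces a structure which covers
both hypotheses of Theorem~\ref{theorem;main}.

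\subsection*{Notation and conventions}

The letter $Q$ always stands for a closed connected manifold of
dimension $n\ge2$.  For a manifold $N$ we write $\dot T^*N$ for the
cotangent bundle with the zero section removed, $\lambda$ for the
tautological $1$-form, $\omega=d\lambda$, and $E$ for the generator of
the fibrewise dilations, so that $\iota(E)\omega=\lambda$.  We put
$X=\dot T^*Q$.

A diffeomorphism, vector field or group action is \emph{homogeneous}
if it preserves~$\lambda$.  The Hamiltonian of a homogeneous vector
field $v$ is the function $h=\lambda(v)$.  It satisfies
$\iota(v)\omega=-dh$ and $Eh=h$.  A homogeneous action of a torus $T$
therefore has a preferred moment map $\Psi$ with values in
$\lie{t}^*$, whose components are $\Psi^v=\lambda(v)$.  (We use the
same letter for an element of $\lie{t}$ and for the vector field it
induces.)  Circle actions have period $1$.  A circle action has
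\emph{weights} $w_1,\dots,w_n$ at a fixed point if its Hamiltonian is
$\pi\sum_jw_j\abs{z_j}^2$ in suitable Darboux coordinates.

\subsection*{Locally toric foliations}

Let an $n$-torus $T$ act effectively on a connected symplectic
$2n$-manifold with moment map $\Psi$, and let $p$ be a point.  By the
local normal form (see~\cite{De88}) a neighborhood of $T\cdot p$ is
equivariantly symplectomorphic to a neighborhood of
$\{0\}\times\mathbb{T}^{n-k}$ in $\C^k\times T^*\mathbb{T}^{n-k}$.
More precisely, there is a basis $v_1,\dots,v_n$ of the integral
lattice such that
\begin{equation}\label{equation;normal}
\Psi^{v_j}-\Psi^{v_j}(p)=
\begin{cases}
\pi\abs{z_j}^2&\text{for $j\le k$},\\
\eta_j&\text{for $j>k$},
\end{cases}
\end{equation}
where the $\eta_j$ are the fibre coordinates on
$T^*\mathbb{T}^{n-k}$.  We call $v_1,\dots,v_k$ the \emph{normals} at
$p$.  Note that the action is free off a set of codimension $2$, and
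that $\Psi$ embeds the orbit space locally in $\lie{t}^*$.

\begin{definition}
A \emph{locally toric foliation} of $X$ is a partition $\F$ of $X$
into compact sets, called \emph{leaves}, with the following
properties.  Dilations map leaves to leaves.  Every leaf lies in a
\emph{chart}, that is, a connected open set with an effective
Hamiltonian action of an $n$-torus all of whose orbits are leaves.  A
leaf is \emph{singular} if its dimension is less than $n$.
\end{definition}

Let $Q$ be Riemannian, let $H(\xi)=\abs{\xi}$, and let
$\Sigma=H^{-1}(1)$.  The geodesic flow is \emph{Liouville integrable}
if near $\Sigma$ there are Poisson commuting smooth functions $F_1=H$,
$F_2,\dots,F_n$ whose differentials are independent on a dense subset
of $\Sigma$.  A point $p$ is \emph{singular} if the span $\ell$ of
their Hamiltonian vector fields at $p$ has dimension $n-k<n$.  The
Hessians of those linear combinations of the $F_j$ which are critical
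at $p$ then descend to $\ell^\omega/\ell$.  The point is
\emph{non-degenerate and elliptic} if, in suitable linear symplectic
coordinates, these Hessians span the same space as
$\abs{z_1}^2,\dots,\abs{z_k}^2$.

\begin{lemma}\label{lemma;foliation}
Under either hypothesis of Theorem~\ref{theorem;main} there is a
locally toric foliation of $X$ on whose leaves $H$ is constant.
\end{lemma}

\begin{proof}
In the toric case take the orbits.  In the Liouville case replace
$F_j$, for $j\ge2$, by the function $\xi\mapsto F_j(\xi/\abs{\xi})$ on
$X$.  Along $\Sigma$ this changes $dF_j$ by a multiple of $dH$.  So
the new functions commute along $\Sigma$, hence everywhere by
homogeneity, and the spaces $\ell$ are unchanged.  Since
$\ell^\omega\subseteq T_p\Sigma$, the Hessians on $\ell^\omega/\ell$
depend only on the restrictions $F_j|_\Sigma$.  We have thus obtained
an integrable system on $X$ with only non-degenerate elliptic
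singularities, whose level sets are compact and are permuted by
dilations.

By the Liouville-Arnold theorem and its elliptic version
\cite{El90,DM91,MZ04}, every component of a level set of such a system
has a neighborhood with an effective Hamiltonian $n$-torus action
whose orbits are components of level sets.  These components are the
required leaves.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Periods and the local model}\label{section;local}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $\F$ is a locally toric foliation of $X$.  We adapt
Duistermaat's period lattice~\cite{Du80} to $\F$ and show that the
local torus actions are homogeneous.  Call a set \emph{saturated} if
it is a union of leaves.  A \emph{period} on a saturated open set is a
symplectic vector field which is tangent to the leaves and whose time
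one map is the identity.

\begin{proposition}\label{proposition;local-model}
Let $U$ be a connected saturated open subset of a chart with
torus~$T$.
\begin{enumerate}
\item\label{item;lattice}
The periods on $U$ are the vector fields induced by the integral
lattice of $T$.
\item\label{item;homogeneous}
The action of $T$ is homogeneous.
\item\label{item;nonzero}
Its preferred moment map $\Psi$ vanishes nowhere, and $\Psi^v(p)=0$
for every normal $v$ at a point $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{item;lattice}~Let $v_1,\dots,v_n$ be a basis of the lattice and
let $u$ be a period.  The set $U_0$ where $T$ acts freely is connected
and dense, and on it $u=\sum_ja_jv_j$ with smooth functions $a_j$.
Because $u$ is symplectic we have $\sum_jda_j\wedge d\Psi^{v_j}=0$.
Contracting with $v_i$ shows that the $a_j$ are constant on orbits.
The time one map of $u$ is therefore translation by
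$\exp\sum_ja_jv_j$.  So the $a_j$ take integer values and are
constant.  The converse is clear.

\eqref{item;homogeneous}~Dilations carry periods to periods.  On a
small connected saturated neighborhood of a leaf, the pullbacks of a
period $v$ by dilations close to the identity form a continuous family
of periods.  By~\eqref{item;lattice} this family is constant.  Hence
$[E,v]=0$, and $v$ preserves $\lambda=\iota(E)\omega$.

\eqref{item;nonzero}~Suppose $\Psi(p)=0$.  As $E\Psi=\Psi$ and $\Psi$
locally separates leaves, small dilations keep $p$ in its leaf.  This
leaf is then invariant under all dilations, which contradicts its
compactness.  A normal $v$ at $p$ vanishes at $p$, and hence so does
$\lambda(v)$.
\end{proof}

By~\eqref{item;lattice} the germs of periods form a local system
$\Per$ of lattices of rank $n$ on $X$.  It is pulled back from the
leaf space, and in particular is trivial along every leaf.  If $\Per$
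is trivial, the leaves are the orbits of an effective homogeneous
action of an $n$-torus on $X$.

Now let $n\ge3$, let $\tilde Q$ be the universal cover of $Q$, and let
$\Gamma=\pi_1(Q)$.  Then $\tilde X=\dot T^*\tilde Q$ is the universal
cover of $X$.  The global sections of the pullback of $\Per$ form a
lattice $\Lambda\cong\Z^n$ of commuting homogeneous vector fields on
$\tilde X$.

\begin{lemma}\label{lemma;cover}
Let $n\ge3$.  Every $v\in\Lambda$ is complete, and its time one map is
a covering transformation $\chi(v)\in\Gamma$.  If $\F$ has a singular
leaf, some $v\in\Lambda$ generates a circle action on $\tilde X$ which
has a fixed point with weights $1,0,\dots,0$.
\end{lemma}

\begin{proof}
On each component of the preimage of a chart, $v$ is the lift of a
single period.  So $v$ is complete and its time one map covers the
identity.  Let $p$ lie on a singular leaf, let $\tilde p$ be a lift of
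$p$, and let $v$ agree near $\tilde p$ with the lift of a normal at
$p$.  Then $\chi(v)$ fixes $\tilde p$, so $\chi(v)=\id$.  The weights
are given by~\eqref{equation;normal}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Convexity and monodromy}\label{section;convex}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The goal of this section is Theorem~\ref{theorem;monodromy}, which
turns the local torus actions into a global one.  It rests on a
convexity property of the moment map of $\tilde X$.

\subsection*{Notation and conventions}

In this section we assume that $n\ge3$, that $\F$ has a singular leaf,
and that $\Gamma$ is finite.  (The last assumption will turn out to
follow from the first two.)  Put $\lie{t}=\Lambda\otimes\R$ and let
$\Lambda_0$ be the kernel of the homomorphism
$\chi\colon\Lambda\to\Gamma$.  Then $T=\lie{t}/\Lambda_0$ is an
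$n$-torus.  It acts effectively and homogeneously on $\tilde X$, and
its orbits are the components of the preimages of the leaves.  The
moment map $\Psi\colon\tilde X\to\lie{t}^*$ has no zeros.  So it
induces a map
\[
\phi\colon P\longrightarrow S
\]
from the compact connected Hausdorff space
$P=\tilde X/(T\times\R_{>0})$ to the sphere $S$ of rays in
$\lie{t}^*$.  We call a subset of $S$ convex if the cone over it is
convex, and we write $S\cap C$ for the set of rays in a cone $C$.

\subsection*{Local convexity}

For $z\in P$ let $C_z$ be the cone in $\lie{t}^*$ on which all normals
at $z$ are non-negative.  By~\eqref{equation;normal} and
Proposition~\ref{proposition;local-model}\eqref{item;nonzero}, $\phi$
maps a neighborhood of $z$ homeomorphically onto a neighborhood of
$\phi(z)$ in $S\cap C_z$.

For nonzero $\zeta\in\lie{t}$ let $S_\zeta$ be the open hemisphere on
which $\zeta$ is positive.  As in~\cite[\S\,4]{CSY21} we identify
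$S_\zeta$ with the affine hyperplane
$\Hyp_\zeta=\{\,\eta\in\lie{t}^*\mid\inner{\eta,\zeta}=1\,\}$ by the
rescaling map $\eta\mapsto\eta/\inner{\eta,\zeta}$.  This
identification preserves convexity and turns $\phi$ into
$\Psi/\Psi^\zeta$.

\subsection*{From local to global}

We need the following special case of the local-global principle.

\begin{theorem}[{\cite[Theorem~3.10]{HNP94}}]\label{theorem;hnp}
Let $\psi$ be a proper map from a connected Hausdorff space to a
finite-dimensional affine space.  Suppose that $\psi$ maps a
neighborhood of each point $z$ homeomorphically onto a neighborhood of
$\psi(z)$ in a convex polyhedral cone with apex $\psi(z)$.  Then
$\psi$ is a homeomorphism onto a closed convex set.
\end{theorem}

\begin{lemma}\label{lemma;hemisphere}
The map $\phi$ sends each component $P'$ of $\phi^{-1}(S_\zeta)$
homeomorphically onto a convex set which is closed in $S_\zeta$.
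\end{lemma}

\begin{proof}
The map $\Psi/\Psi^\zeta\colon P'\to\Hyp_\zeta$ is proper because $P$
is compact.  The normals at $z$ vanish on $\phi(z)$, so
$C_z\cap\Hyp_\zeta$ is a convex polyhedral cone with apex at the image
of $z$.  Now apply Theorem~\ref{theorem;hnp}.
\end{proof}

The next statement is a case of the convexity theorem of
Banyaga-Molino~\cite{BM93} and Lerman~\cite{Le02}, whose proof also
starts from hemispheres.  Taking $\zeta$ to be a normal gives a short
argument.

\begin{proposition}\label{proposition;cone}
The moment map induces a homeomorphism
$\tilde X/T\to C\setminus\{0\}$, where $C\ne\lie{t}^*$ is a convex
polyhedral cone with non-empty interior.  The primitive inward normals
to the facets of $C$ generate $\Lambda_0$.
\end{proposition}

\begin{proof}
Near a singular orbit there is a point $y\in P$ with exactly one
normal $v$.  Let $P'$ be the component of $\phi^{-1}(S_v)$ whose
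closure $\bar P'$ contains $y$.

We first show that $\phi$ is injective on $\bar P'$.  Let
$z\in\bar P'$, let $D$ be a small open ball about $\phi(z)$, and let
$O$ be the neighborhood of $z$ which is mapped homeomorphically onto
$D\cap C_z$.  The set $O\cap\phi^{-1}(S_v)$ is connected and meets
$P'$, so it equals $O\cap P'$.  Its image $D\cap C_z\cap S_v$ is open
in $D\cap\phi(P')$ by Lemma~\ref{lemma;hemisphere}, and it is closed
there because $C_z$ is closed.  Since $D\cap\phi(P')$ is convex, it
follows that
\[
\phi(O\cap P')=D\cap\phi(P').
\]
Two distinct points of $\bar P'$ with the same image would give two
disjoint sets $O$ satisfying this equation for the same $D$.  That
would contradict the injectivity of $\phi$ on $P'$.

Hence $\phi$ maps $\bar P'$ homeomorphically onto $S\cap C$, where $C$
is a closed convex cone on which $v\ge0$.  The frontier
$\bar P'\setminus P'$ corresponds to $S\cap C\cap v^\perp$.  It is
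connected, because the convex cone $C\cap v^\perp$ has dimension
$n-1\ge2$.

Consider the component of the zero set of the vector field $v$ which
lies over $y$, and let $Z$ be its image in $P$.  The weights of $v$
are $1,0,\dots,0$ all along this component, so $v$ is a normal at
every point of $Z$.  Thus near $Z$ we have $\Psi^v\ge0$, with equality
only on $Z$.  This shows that $Z$ meets the frontier in an open and
closed subset, and therefore contains it.  At a frontier point $z$ the
set $O\cap P'$ above is then dense in $O$.  So $\bar P'$ is open, and
$\bar P'=P$.

The cone $C$ agrees with $C_z$ near the ray $\phi(z)$.  By compactness
it is polyhedral, and its facet normals are the normals at the points
of $P$.  The preimage of the interior of $C$ is a principal $T$-bundle
over a convex set, so it has fundamental group $\Lambda_0$.  Its
complement is a union of submanifolds of codimension $2$, whose
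meridians are the facet normals.  These generate $\Lambda_0$ because
$\tilde X$ is simply connected.
\end{proof}

\begin{theorem}\label{theorem;monodromy}
The group $\Gamma$ is abelian and the local system $\Per$ is trivial.
\end{theorem}

\begin{proof}
The group $\Gamma$ preserves $\lambda$ and $\Lambda$.  It therefore
acts linearly on $\lie{t}^*$, and $\Psi$ is equivariant.  The interior
of $C$ is convex and does not contain $0$, so averaging one of its
points over $\Gamma$ gives a fixed point $\eta\in C\setminus\{0\}$.
By Proposition~\ref{proposition;cone} the $\Gamma$-invariant set
$\Psi^{-1}(\eta)$ is a single orbit.  Its image in $X$ is thus a leaf
$L$ with connected preimage, which means that $\pi_1(L)\to\Gamma$ is
surjective.  Both assertions follow, since $L$ is a torus along which
$\Per$ is trivial.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
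\section{A gap for the Maslov index}\label{section;maslov}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Loops of contactomorphisms of a cosphere bundle are known to restrict
the topology of the base if their Hamiltonians have a sign; see
Chernov-Nemirovski~\cite{CN10},
Guillermou-Kashiwara-Schapira~\cite{GKS12}, and the Bott-Samelson
theorems of Frauenfelder-Labrousse-Schlenk~\cite{FLS15} and
Dahinden~\cite{Da18}.  In this section we obtain a restriction from
the Maslov index alone.

\subsection*{Notation and conventions}

In this section $N$ is a connected and simply connected manifold of
dimension $n\ge3$, without boundary but possibly non-compact.  A
\emph{homogeneous isotopy} is a smooth family $(f_t)$ of homogeneous
diffeomorphisms of $\dot T^*N$ with $f_0=\id$.  We denote its
Hamiltonian by $h_t$.  It is \emph{positive} if $h_t>0$ for all $t$,
and it is a \emph{loop} if $f_1=\id$.

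Let $V_p$ be the tangent space at $p$ to the cotangent fibre through
$p$.  The \emph{Maslov index} $\mu(f)$ of a loop $f$ is the Maslov
index of the loop of Lagrangian subspaces
\begin{equation}\label{equation;loop}
t\longmapsto(d_pf_t)^{-1}\bigl(V_{f_t(p)}\bigr),\qquad0\le t\le1.
\end{equation}
It is independent of $p$, invariant under homotopy, and additive.  We
choose the sign so that a circle action which has a fixed point with
weights $w_j$ has index
\begin{equation}\label{equation;weights}
\mu=2(w_1+\dots+w_n).
\end{equation}

\begin{theorem}\label{theorem;gap}
Let $f$ be a loop of homogeneous diffeomorphisms of $\dot T^*N$ with
$\mu(f)\ne0$.
\begin{enumerate}
\item\label{item;gap}
$N$ is compact and $\abs{\mu(f)}\ge n-1$.
\item\label{item;positive}
If $f$ is positive, then $\abs{\mu(f)}\ge n$.
\end{enumerate}
\end{theorem}

\subsection*{Sheaves}

We use sheaves of vector spaces over $\kk=\Z/2\Z$ and follow the
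conventions of~\cite{KS90}.  In particular the complex $\kk[d]$ sits
in degree $-d$.  The proof of Theorem~\ref{theorem;gap} relies on two
known results.

\begin{theorem}[{\cite[Theorem~3.7, Propositions~3.2 and~4.8, and
      \S\,4.1]{GKS12}}]\label{theorem;gks}
Let $(f_t)_{t\in\R}$ be a homogeneous isotopy and let $x\in N$.  There
is a locally bounded complex of sheaves $G$ on $N\times\R$, with
restrictions $G_t$ to $N\times\{t\}$, such that the following hold.
\begin{enumerate}
\item
$G_0$ is the skyscraper sheaf $\kk_x$.  Off the zero section the
microsupport of $G$ lies in the conic Lagrangian submanifold
\[
W=\bigl\{\,\bigl(f_t(\xi);t,-h_t(f_t(\xi))\bigr)\bigm|
\xi\in\dot T^*_xN,\ t\in\R\,\bigr\}.
\]
\item
The support of $G$ is proper over $\R$, and $R\Gamma(N;G_t)\cong\kk$
for all $t$.
\item\label{item;continuation}
If $h_t\ge0$ for all $t$, there are morphisms $G_s\to G_t$ for
$s\le t$ which induce isomorphisms on $R\Gamma(N;\cdot)$.
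\end{enumerate}
\end{theorem}

If between the times $0$ and $s$ the isotopy runs through a geodesic
flow for a small time $\varepsilon>0$, then $G_s\cong\kk_D[n]$, where
$D$ is the open ball of radius $\varepsilon$ about $x$.  This is the
basic example in~\cite[\S\,3]{GKS12}.

Now let $G$ be any bounded complex on a manifold $M$ whose
microsupport, off the zero section, lies in a conic Lagrangian
submanifold $W$ of $\dot T^*M$.  Let $q\in W$ lie over $y\in M$.  A
\emph{test function} at $q$ is a function $u$ with $u(y)=0$ such that
the graph of $du$ meets $W$ transversely at $q$.  The associated
\emph{Morse complex} is $m_u=(R\Gamma_{\{u\ge0\}}G)_y$.

\begin{theorem}[{\cite[Propositions~7.5.3 and~7.5.6]{KS90}}]
\label{theorem;shift}
Let $c$ be a path in $W$ and let $u_0$ and $u_1$ be test functions at
its endpoints.  Suppose that $c^*T(T^*M)$ has a symplectic
trivialization in which the tangent spaces to $W$ are constant, the
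tangent spaces to the cotangent fibres form a loop of Maslov index
$\mu$, and the graphs of $du_0$ and $du_1$ have the same tangent
space.  Then $m_{u_1}\cong m_{u_0}[d]$ with $\abs{d}=\abs{\mu}$.
\end{theorem}

\subsection*{Proof of the gap theorem}

Reparametrize the loop so that $f_t=\id$ for all $t$ outside a compact
subinterval of $(0,1)$.  Fix $x\in N$ and let $G$ be as in
Theorem~\ref{theorem;gks}.  For $t$ near $0$ or $1$ the manifold $W$
lies in the conormal bundle of the line $\{x\}\times\R$, so away from
this line the cohomology sheaves of $G$ are locally constant.  The set
$U=N\setminus\{x\}$ is simply connected.  Hence $G_1$ is a bounded
complex with compact support whose cohomology sheaves are constant on
$U$.  Let $A$ be its stalk at $x$ and $B$ its stalk at a point of $U$.

\begin{lemma}\label{lemma;triangle}
There is a distinguished triangle $\kk[d]\to A\to B\to\kk[d+1]$ with
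$\abs{d}=\abs{\mu(f)}$.
\end{lemma}

\begin{proof}
Choose coordinates $y_1,\dots,y_n$ centered at $x$ and let $p$ be the
covector $dy_1$ at $x$.  The map
\[
\Theta(\xi;t,\tau)=\bigl(f_t(\xi);t,\tau-h_t(f_t(\xi))\bigr)
\]
preserves $\lambda+\tau\,dt$ and carries
$\dot T^*_xN\times\R\times\{0\}$ onto $W$.  It is the identity for $t$
near $0$ and~$1$.  Use $d\Theta$ as a trivialization along the path
$c(t)=\Theta(p;t,0)$.  The tangent spaces to $W$ are then constant.
The tangent spaces to the cotangent fibres become the direct sum of
the loop~\eqref{equation;loop} and the constant line
$\R\,\partial/\partial\tau$.

For $i=0$, $1$ the function $u_i=y_1+(t-i)^2$ is a test function at
$c(i)$, and Theorem~\ref{theorem;shift} gives
$m_{u_1}\cong m_{u_0}[d]$.  The set $\{u_i<0\}$ meets small balls
about $(x,i)$ in non-empty convex sets disjoint from $\{x\}\times\R$.
So $m_{u_i}$ is the fibre of a morphism from the stalk of $G_i$ at $x$
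to its stalk at a point of $U$.  For $i=0$ this yields $m_{u_0}=\kk$,
and for $i=1$ it yields the triangle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem;gap}]
\eqref{item;gap}~If $B=0$, then
$\kk\cong R\Gamma(N;G_1)\cong A\cong\kk[d]$, which contradicts
$d\ne0$.  So $B\ne0$.  The compact support of $G_1$ is then all of
$N$.

Let $a\le b$ be the lowest and the highest degree in which $B$ has
cohomology.  For a vector space $K$ the group
$H^j_c(U;K)=H^j(N,x;K)$ vanishes unless $2\le j\le n$, and it equals
$K$ for $j=n$.  The hypercohomology spectral sequence therefore gives
\[
H_c^{a+1}(U;G_1)=0,\qquad H_c^{b+n}(U;G_1)\cong H^b(B)\ne0.
\]
We insert this in the long exact sequence
\[
\cdots\to H^j_c(U;G_1)\to H^j(N;G_1)\to H^j(A)\to
H^{j+1}_c(U;G_1)\to\cdots,
\]
in which $H^j(N;G_1)=0$ for $j\ne0$.

If $a\ne0$, the sequence gives $H^a(A)=0$.  By
Lemma~\ref{lemma;triangle}, $H^a(B)$ then injects into
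$H^{a+1}(\kk[d])$.  Thus
\begin{equation}\label{equation;bottom}
a=0\qquad\text{or}\qquad d=-a-1.
\end{equation}
If $b+n\ne0$, the sequence gives $H^{b+n-1}(A)\ne0$.  Since
$H^{b+n-1}(B)=0$, this forces $H^{b+n-1}(\kk[d])\ne0$.  Thus
\begin{equation}\label{equation;top}
b=-n\qquad\text{or}\qquad d=1-n-b.
\end{equation}
The first alternatives in~\eqref{equation;bottom}
and~\eqref{equation;top} cannot both hold, because $a\le b$.  Nor can
the second alternatives, which would give $a=b+n-2>b$.  We are left
with two cases:
\begin{equation}\label{equation;cases}
\begin{aligned}
b&=-n&&\text{and}&d&=-a-1\ge n-1;\\
a&=0&&\text{and}&d&=1-n-b\le1-n.
\end{aligned}
\end{equation}

\eqref{item;positive}~Let $g_t$ be the geodesic flow of a metric on
the compact manifold $N$.  Follow the path $g_{\varepsilon s}$ and
then the path $f_s\circ g_{\varepsilon(1-s)}$, where $0\le s\le1$ and
$f$ has its original positive parametrization.  For small
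$\varepsilon>0$ both paths are positive, and together they form a loop
homotopic to $f$.  Parametrize this loop smoothly, with non-negative
Hamiltonian, and apply the preceding discussion to it.

Theorem~\ref{theorem;gks}\eqref{item;continuation} provides a nonzero
morphism $\kk_D[n]\to G_1$, that is, a nonzero element of
$H^{-n}(D;G_1)$.  As $G_1$ is locally constant on $D\setminus\{x\}$,
we have $R\Gamma(D;G_1)\cong A$.  Hence $H^{-n}(A)\ne0$.

Suppose that $\abs{d}=n-1$.  In the first case
of~\eqref{equation;cases} we get $a=-n$, and we saw above that
$H^a(A)=0$.  In the second case $B$ and $\kk[d]$, and hence $A$, have
no cohomology in negative degrees.  Both cases are contradictory.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The classification}\label{section;classification}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

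We treat foliations with and without singular leaves separately.  In
the first case no metric is needed.

\subsection*{Foliations with a singular leaf}

\begin{theorem}\label{theorem;singular}
Let $\F$ be a locally toric foliation of $\dot T^*Q$ which has a
singular leaf.
\begin{enumerate}
\item\label{item;global}
The leaves are the orbits of an effective homogeneous action of an
$n$-torus.
\item\label{item;list}
$Q$ is diffeomorphic to $\Sph^2$, $\R\mathbb{P}^2$, or a
three-dimensional lens space.
\item\label{item;round}
If $n=3$, a homogeneous diffeomorphism carries the lift of $\F$ to
$\dot T^*\tilde Q$ onto the foliation of the round sphere $\Sph^3$
described in Section~\ref{section;examples}.
\end{enumerate}
\end{theorem}

\begin{proof}
\eqref{item;global}--\eqref{item;list}~Let $n\ge3$.  By
Lemma~\ref{lemma;cover} and~\eqref{equation;weights} there is a
homogeneous circle action on $\dot T^*\tilde Q$ of Maslov index $2$.
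Theorem~\ref{theorem;gap}\eqref{item;gap} shows that $\Gamma$ is
finite and that $n=3$.  Theorem~\ref{theorem;monodromy} now
gives~\eqref{item;global} and tells us that $\Gamma$ is abelian.  By
Perelman's theorem (see~\cite{MT07}) a closed $3$-manifold with finite
fundamental group is the quotient of $\Sph^3$ by a free linear action.
An abelian group acting in this way is cyclic, so $Q$ is a lens space.

Let $n=2$.  Average a Riemannian norm over the leaves, using the local
torus actions.  A level set of the result is a saturated hypersurface
$\Sigma$ diffeomorphic to the cosphere bundle.  By
Proposition~\ref{proposition;local-model}\eqref{item;nonzero} we have
$k\le1$ in~\eqref{equation;normal}.  So the leaf space of $\Sigma$ is
a compact connected $1$-manifold whose boundary points are the
singular leaves.  It is therefore an interval.  Hence $\Per$ is
trivial and $\Sigma$ is a union of two solid tori.  It follows that
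$\pi_1(\Sigma)$ and its quotient $\pi_1(Q)$ are cyclic, so $Q$ is
$\Sph^2$ or $\R\mathbb{P}^2$.

\eqref{item;round}~Let $C$ be the cone of
Proposition~\ref{proposition;cone}.  The Maslov index is a
homomorphism $\mu\colon\Lambda_0\to\Z$ which equals $2$ on every facet
normal.  The facet normals span $\lie{t}$, so they are the vertices of
a lattice polygon $\Delta$ in the affine plane $\{\mu=2\}$, and the
cone over $\Delta$ is dual to $C$.

Two adjacent vertices of $\Delta$ are part of a lattice basis, so no
edge has a lattice point in its interior.  A lattice point $v$ in the
interior of $\Delta$ would satisfy $\Psi^v>0$.  It would thus generate
a positive loop of index $2$, which is excluded by
Theorem~\ref{theorem;gap}\eqref{item;positive}.  So the vertices are
the only lattice points of $\Delta$.  Then no two of them are
congruent modulo $2$, and any three span a unimodular triangle.  Hence
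$\Delta$ is a unimodular triangle or a unit square.

A compact connected toric contact manifold of dimension $>3$ on which
the action is not free is determined by its moment
cone~\cite[Theorem~2.18]{Le03}.  The triangle corresponds to $\Sph^5$,
which is not diffeomorphic to the cosphere bundle
$\Sph^2\times\Sph^3$.  So $\Delta$ is a unit square.  This reasoning
applies equally to the round sphere, and the assertion follows.
\end{proof}

\subsection*{Foliations without singular leaves}

Here we follow Toth and Zelditch~\cite{TZ02} in combining two
theorems.  The first is due to Ma\~n\'e~\cite{Ma87} (see
also~\cite[Ch.~2]{Pa99}).  Suppose the unit cosphere bundle $\Sigma$
of a closed Riemannian manifold carries a continuous field of
Lagrangian subspaces which is tangent to $\Sigma$ and invariant under
the geodesic flow.  Then this field is transverse to the cotangent
fibres and the metric has no conjugate points.  The second, due to
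Burago and Ivanov~\cite{BI94}, says that a Riemannian torus without
conjugate points is flat.

\begin{theorem}\label{theorem;regular}
Let $Q$ be Riemannian and let $\F$ be a locally toric foliation of
$\dot T^*Q$ without singular leaves.  If $\abs{\xi}$ is constant on
the leaves, then $Q$ is a flat torus.
\end{theorem}

\begin{proof}
The leaves in $\Sigma$ are Lagrangian tori and hence are invariant
under the geodesic flow.  By Ma\~n\'e's theorem each such leaf $L$ is
a finite covering of $Q$ and its induced metric has no conjugate
points.  So $L$ is a flat torus and $Q$ is flat.

The closed form $\lambda|_L$ has length $1$ everywhere.  Write it as
$\beta+du$ with $\beta$ parallel.  At a maximum of $u$ we find
$\abs{\beta}=1$, and integrating $\abs{\beta+du}^2=1$ over $L$ then
gives $du=0$.  Thus the leaf through $\xi\in T_x^*Q$ consists of the
parallel transports of $\xi$.  Its degree over $Q$ is the size of the
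holonomy orbit of $\xi$.

This degree is the ratio of the volumes of $L$ and $Q$, so it depends
continuously on $\xi$ and is constant.  Hence the finite holonomy
group acts freely on unit covectors.  On the other hand, an isometry
of $\R^n$ without fixed points has a linear part with eigenvalue $1$.
So the holonomy is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem;main}]
Apply Theorem~\ref{theorem;singular} or Theorem~\ref{theorem;regular}
to the foliation of Lemma~\ref{lemma;foliation}.  In the first case
the torus action preserves $\abs{\xi}$, because its orbits are the
leaves.  Toric integrability of flat tori, and the rest of the
converse, are verified at the start of Section~\ref{section;examples}.
\end{proof}

\begin{remarks}
(i)~The proof of Lemma~\ref{lemma;foliation} works for every compact
energy level which is transverse to $E$ and meets each ray of $X$
once.  Theorem~\ref{theorem;singular} therefore also applies to
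Finsler metrics, and to natural mechanical systems at energies above
the maximum of the potential.

(ii)~The area of the polygon in the proof of
Theorem~\ref{theorem;singular}\eqref{item;round} can also be found
from the formula of Abreu and Macarini~\cite{AM20} for the mean Euler
characteristic.
\end{remarks}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{section;examples}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection*{Constant curvature}

A flat torus is toric integrable by the cotangent lift of its action
on itself.  On the round sphere $\Sph^n$ the flow of $\abs{\xi}$ is
periodic and commutes with a maximal torus of $\mathbf{SO}(n+1)$.
Dividing by a finite kernel, we obtain an effective homogeneous action
of a torus of dimension $\lfloor(n+3)/2\rfloor$ which preserves
$\abs{\xi}$.  This dimension equals $n$ for $n=2$ and $n=3$, and in
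these cases the orbits form a locally toric foliation.  The action
commutes with the antipodal map and with every cyclic subgroup of the
maximal torus.  So it descends, again modulo a finite kernel, to
$\R\mathbb{P}^2$ and to all lens spaces.

\subsection*{Tori of smaller dimension}

For $n\ge4$ the same construction gives a torus of dimension less than
$n$ whose moment map takes values in a halfspace.  Among such actions
with connected stabilizers its dimension cannot be exceeded.

\begin{theorem}\label{theorem;rank}
Let $n\ge3$ and let a torus $T$ of dimension $r\ge3$ act effectively
and homogeneously on $X=\dot T^*Q$.  Suppose that
$C=\Psi(X)\cup\{0\}$ is not all of $\lie{t}^*$.  Then $\pi_1(Q)$ is
finite.  If moreover all stabilizers are connected, then
$r\le(n+3)/2$.
\end{theorem}

\begin{proof}
Because $r\ge3$, the set $C$ is a convex polyhedral cone by the
theorem of Chiang and Karshon~\cite{CK10}.  It has non-empty interior
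because the action is effective.  Let $v$ be an inward normal to a
facet.  The zero set $Z$ of $\Psi^v$ consists of minima of $\Psi^v$.
So it is a union of components of the zero set of the vector field
$v$, and is a symplectic submanifold.

The image $\Psi(Z)$ contains all nonzero points of the facet.  By
Sard's theorem there is a point $p\in Z$ where $d\Psi$ has rank $r-1$.
The stabilizer $T_p$ then has Lie algebra $\R v$, so we may assume
that $v$ generates a circle subgroup.  Its weights at $p$ are
non-negative and not all zero; let $w$ be their sum.  Since this
circle action has a fixed point, it lifts to $\dot T^*\tilde Q$.
Theorem~\ref{theorem;gap} shows that $\tilde Q$ is compact and that
$2w\ge n-1$.

Now suppose that all stabilizers are connected.  Then $T_p$ is the
circle, and the stabilizers of nearby points are trivial or equal to
$T_p$.  So all weights are $0$ or $1$, and $Z$ has dimension $2(n-w)$
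at $p$.  The orbit $T\cdot p$ is an isotropic submanifold of $Z$ of
dimension $r-1$.  Therefore $r-1\le n-w\le(n+1)/2$.
\end{proof}

The bound is attained by the round sphere of odd dimension $n=2m+1$.
Here $X$ is equivariantly diffeomorphic to the punctured quadric
$\sum_{j=0}^mx_jy_j=0$ in $\C^{2m+2}$, on which
$(s,s_0,\dots,s_m)\in\mathbb{T}^{m+2}$ acts by $x_j\mapsto s_jx_j$
and $y_j\mapsto ss_j^{-1}y_j$.  Every stabilizer is defined by
equations of the form $s_j=1$ and $s_j=s$, and is therefore connected.

\begin{problem}
Does the inequality $r\le(n+3)/2$ of Theorem~\ref{theorem;rank} remain
true if the stabilizers are allowed to be disconnected?
\end{problem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{99}

\bibitem{AM20}
M. Abreu and L. Macarini, \emph{On the mean Euler characteristic of
  Gorenstein toric contact manifolds}, Int. Math. Res. Not. (2020),
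4465--4495.

\bibitem{BM93}
A. Banyaga and P. Molino, \emph{G\'eom\'etrie des formes de contact
  compl\`etement int\'egrables de type toriques}, S\'eminaire Gaston
Darboux 1991--1992, Montpellier, 1993, pp.~1--25.

\bibitem{BI94}
D. Burago and S. Ivanov, \emph{Riemannian tori without conjugate
  points are flat}, Geom. Funct. Anal. \textbf{4} (1994), 259--269.

\bibitem{CSY21}
Y. Chen, R. Sjamaar, and X. Yang, \emph{The convexity package for
  Hamiltonian actions on conformal symplectic manifolds}, Math. Z.
\textbf{298} (2021); preprint 2019.

\bibitem{CN10}
V. Chernov and S. Nemirovski, \emph{Non-negative Legendrian isotopy in
  $ST^*M$}, Geom. Topol. \textbf{14} (2010), 611--626.

\bibitem{CK10}
R. Chiang and Y. Karshon, \emph{Convexity package for momentum maps on
  contact manifolds}, Algebr. Geom. Topol. \textbf{10} (2010),
925--977.

\bibitem{CV80}
Y. Colin de Verdi\`ere, \emph{Spectre conjoint d'op\'erateurs
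  pseudo-diff\'erentiels qui commutent. II. Le cas int\'egrable},
Math. Z. \textbf{171} (1980), 51--73.

\bibitem{Da18}
L. Dahinden, \emph{The Bott-Samelson theorem for positive Legendrian
  isotopies}, Abh. Math. Semin. Univ. Hambg. \textbf{88} (2018),
87--96.

\bibitem{De88}
T. Delzant, \emph{Hamiltoniens p\'eriodiques et images convexes de
  l'application moment}, Bull. Soc. Math. France \textbf{116} (1988),
315--339.

\bibitem{DM91}
J.-P. Dufour and P. Molino, \emph{Compactification d'actions de $\R^n$
  et variables action-angle avec singularit\'es}, Symplectic geometry,
groupoids, and integrable systems, MSRI Publ., vol.~20, Springer,
1991, pp.~151--167.

\bibitem{Du80}
J. J. Duistermaat, \emph{On global action-angle coordinates},
Comm. Pure Appl. Math. \textbf{33} (1980), 687--706.

\bibitem{El90}
L. H. Eliasson, \emph{Normal forms for Hamiltonian systems with
  Poisson commuting integrals---elliptic case},
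Comment. Math. Helv. \textbf{65} (1990), 4--35.

\bibitem{FLS15}
U. Frauenfelder, C. Labrousse, and F. Schlenk, \emph{Slow volume
  growth for Reeb flows on spherizations and contact Bott-Samelson
  theorems}, J. Topol. Anal. \textbf{7} (2015), 407--451.

\bibitem{GKS12}
S. Guillermou, M. Kashiwara, and P. Schapira, \emph{Sheaf quantization
  of Hamiltonian isotopies and applications to nondisplaceability
  problems}, Duke Math. J. \textbf{161} (2012), 201--245.

\bibitem{HNP94}
J. Hilgert, K.-H. Neeb, and W. Plank, \emph{Symplectic convexity
  theorems and coadjoint orbits}, Compositio Math. \textbf{94} (1994),
129--180.

\bibitem{KS90}
M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Grundlehren
Math. Wiss., vol.~292, Springer, 1990.

\bibitem{Lee}
C. R. Lee, \emph{Obstructions to toric integrable geodesic flows in
  dimension $3$}, preprint.

\bibitem{LT11}
C. R. Lee and S. Tolman, \emph{Toric integrable geodesic flows in odd
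  dimensions}, Math. Res. Lett. \textbf{18} (2011), 1013--1022.

\bibitem{Le02}
E. Lerman, \emph{A convexity theorem for torus actions on contact
  manifolds}, Illinois J. Math. \textbf{46} (2002), 171--184.

\bibitem{Le03}
E. Lerman, \emph{Contact toric manifolds}, J. Symplectic Geom.
\textbf{1} (2003), 785--828.

\bibitem{LS02}
E. Lerman and N. Shirokova, \emph{Completely integrable torus actions
  on symplectic cones}, Math. Res. Lett. \textbf{9} (2002), 105--115.

\bibitem{Ma87}
R. Ma\~n\'e, \emph{On a theorem of Klingenberg}, Dynamical systems and
bifurcation theory, Pitman Res. Notes Math. Ser., vol.~160, Longman,
1987, pp.~319--345.

\bibitem{MZ04}
E. Miranda and N. T. Zung, \emph{Equivariant normal form for
  nondegenerate singular orbits of integrable Hamiltonian systems},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{37} (2004), 819--839.

\bibitem{MT07}
J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e
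  conjecture}, Clay Math. Monogr., vol.~3, Amer. Math. Soc., 2007.

\bibitem{Pa99}
G. P. Paternain, \emph{Geodesic flows}, Progr. Math., vol.~180,
Birkh\"auser, 1999.

\bibitem{TZ02}
J. A. Toth and S. Zelditch, \emph{Riemannian manifolds with uniformly
  bounded eigenfunctions}, Duke Math. J. \textbf{111} (2002), 97--132.

\end{thebibliography}

\end{document}
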